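\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{plain}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\newtheorem*{theorem4}{Theorem 4}
\newtheorem*{theorem5}{Theorem 5}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{flushleft}
{\Large\textbf{An indecomposability theorem for groups of finite dp-rank}}
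\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\noindent\textbf{Abstract:} Let $G$ be a group of dp-rank $d$, and let $S$ be a definable subset that contains the identity and is closed under inversion and conjugation. We prove that $S^{4d}$ is an approximate subgroup. No stability, amenability or small doubling is assumed. The result follows from a combinatorial theorem about VC-sets in arbitrary groups.

From it we obtain an analogue of Zilber's indecomposability theorem: the group generated by $S$ is definable unless it carries a non-zero homogeneous quasimorphism bounded on $S$. We deduce that a definably amenable group of finite dp-rank has definable derived subgroup, that an infinite perfect definably simple group of finite dp-rank is simple exactly when $G=G^{00}$, and that no group of finite dp-rank has an acylindrically hyperbolic quotient.

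The combinatorial theorem also applies to arbitrary NIP groups. There it shows that a connected quotient by a type-definable normal subgroup is always compact, so that bounded index need not be assumed. Finally, we answer positively Stonestrom's question on the Archimedean rank of $G/G^{00}_\phi$, and answer negatively the question of Chernikov, Pillay and Simon of whether naming $G^{00}$ preserves NIP.\medskip

\noindent\textbf{AI Declaration:} This paper was produced by an AI system. Stonestrom \cite{stonestrom} has asked that piecewise strong f-genericity not be used in such work. Neither that notion nor any result depending on it is used here.\medskip

\noindent\textbf{Notation:} $T$ is a complete theory with monster model $\C$, and $G$ is a definable group, identified with $G(\C)$ unless we say otherwise. `Definable' allows parameters. The letter $\Gamma$ denotes an abstract group. We write $x^h=h^{-1}xh$, $[x,h]=x^{-1}x^h$ and $[n]=\{1,\dots,n\}$. For a subset $S$ of a group, $S^k$ is the set of products of $k$ elements of $S$. \underline{By a \emph{normal set} we always mean a subset that contains $1$} and is closed under inversion and conjugation. An \emph{approximate subgroup} is a symmetric set $Y\ni1$ such that finitely many left translates of $Y$ cover $Y^2$; every $Y^k$ is then covered in the same way.
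}

\section{Introduction}

The structure theory of NIP groups has mostly been a theory of compact objects attached to them, namely the quotient $G/G^{00}$ and the Ellis group. A recent example is Stonestrom's paper \cite{stonestrom}. It bounds the size of the Ellis group and, extending ideas of Hrushovski \cite{hrushovski}, shows that VC-density controls the dimension of these compact groups. Its strongest structural conclusions hold in theories of bounded VC-codensity, and it presents itself as the first step towards a theory of NIP approximate groups. In all of this work some compactness is available from the start: one begins with a subgroup of bounded index, a compact flow, or an approximate subgroup.

Much less is known about the internal structure of the groups themselves, even in finite dp-rank. This class contains the groups of finite Morley rank, and the groups definable in o-minimal structures, in the $p$-adics, in algebraically closed valued fields, and more generally in theories of bounded VC-codensity. Is the derived subgroup definable? What does a conjugacy class generate? Is a definably simple group simple? In finite Morley rank these questions are settled by Zilber's indecomposability theorem \cite{zilber}, whose proof lets the rank of $S^n$ increase until it stabilizes. That argument is useless for dp-rank. An interval in a real closed field already has full rank, but its iterated sums grow forever.

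Our main result identifies what does stabilize. It also shows that, for normal sets, the compactness mentioned above comes for free.

\begin{theorem1}
Let $G$ be a group of dp-rank at most $d$, and let $S\subseteq G$ be a definable normal set. Then $S^{4d}$ is an approximate subgroup.
\end{theorem1}

This is Theorem \ref{dp main}. Normality cannot be dropped, finite dp-rank cannot be weakened to strong dependence, and the exponent must grow linearly with $d$; see Section \ref{examples}. The underlying statement, Theorem \ref{main}, concerns a single VC-set in an arbitrary group. It has a finitary form: if $S$ is a normal set in any group and the translates of $S^{2d}$ have VC-dimension at most $d$, then $S^{4d}$ is a $K$-approximate subgroup, with $K$ depending only on $d$.

The main difficulty is non-commutativity. It is tempting to argue that differences $a^{-1}b$ of elements of the same type are negligible, and that products of negligible elements are negligible. The second step is false even in the o-minimal setting, as the groups built from $\widetilde{\mathrm{SL}_2(\R)}$ in \cite{conversano_pillay} show. So we never multiply such differences. We instead call $(a,b)$ a `short step' if it starts an indiscernible sequence and $a^{-1}b\in S^2$. We show that any number of \emph{independent} short steps, taken simultaneously, move a product only a bounded distance. A counting argument upgrades this to the statement that the ends of any \emph{path} of short steps are a bounded distance apart. Finally, Ramsey's theorem produces, after a two-sided translation, a path between any two elements of $S^k$ of the same type.

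Once Theorem 1 is known, the group generated by $S$ can be described completely at large scale.

\begin{theorem2}
Let $G$ be a group of finite dp-rank, $S\subseteq G$ a definable normal set, and $\Gamma=\langle S\rangle$. There are a finite-dimensional normed space $V$ and a homogeneous quasimorphism $\Gamma\to V$ which is a quasi-isometry for the word metric of $S$. In particular, $\Gamma$ is definable if and only if every homogeneous quasimorphism $\Gamma\to\R$ that is bounded on $S$ is zero.
\end{theorem2}

This is Theorem \ref{generation}. The condition on quasimorphisms plays the role of Zilber's indecomposability hypothesis. Some condition is needed, as the set $\{0,\pm1\}$ in a field of characteristic zero shows. Ordinary homomorphisms would not suffice, because of $\widetilde{\mathrm{SL}_2(\R)}$.

We can now address the questions above. Write $Q(G)$ for the space of all homogeneous quasimorphisms $G\to\R$, with no definability requirement.

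\begin{theorem3}
Let $G$ be a group of finite dp-rank.
\begin{enumerate}
\item $Q(G)/\Hom(G,\R)$ is finite-dimensional. It vanishes if and only if $[G,G]$ is definable.
\item If $G$ is definably amenable, then $[G,G]$ is definable.
\item If $G$ is definably simple and $G=G^{00}$, then every non-trivial normal subgroup of $G$ contains $[G,G]$. Hence an infinite perfect definably simple group is simple if and only if $G=G^{00}$.
\end{enumerate}
\end{theorem3}

These are Theorems \ref{commutator}, \ref{amenable} and \ref{simple}. The finite-dimensionality in (1) holds over every model, and so excludes all acylindrically hyperbolic groups from being quotients of groups of finite dp-rank.

Outside finite dp-rank Theorem 1 fails, but Theorem \ref{main} still applies one formula at a time. If $H$ is a type-definable normal subgroup of $G$, of any index, then the definable supersets of $H$ give a group topology on $G/H$. For $H$ of bounded index this is the logic topology.

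\begin{theorem4}
Suppose that $T$ is NIP and that $H$ is a type-definable normal subgroup of $G$. Then the intersection of the open subgroups of $G/H$ has bounded size. In particular, if $G/H$ is connected, then $H\supseteq G^{00}$ and $G/H$ is compact.
\end{theorem4}

This is Theorem \ref{connected}. We complement it with a dimension bound, Proposition \ref{local}: if $\phi$ is a bi-invariant NIP formula of VC-codensity $\delta$, in an arbitrary theory, then $G/G^{00}_\phi$ is an inverse limit of Lie groups of dimension at most $4\delta^2$. Theorem 5 of \cite{stonestrom} gives the bound $16\delta^2$ when the whole theory is NIP, and Section 7 there asks whether that assumption can be removed.

Lastly, the example that separates strong dependence from finite dp-rank also settles a question of Chernikov, Pillay and Simon \cite{cps}, which is recalled as open in Section 7 of \cite{stonestrom}.

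\begin{theorem5}
There is a superstable expansion $G$ of $(\Z,+)$ such that the expansion of the monster model by a predicate for $G^{00}$ has the independence property.
\end{theorem5}

This is Theorem \ref{naming}; given a theorem of Conant \cite{conant}, its proof is short.

\subsection{Earlier work}

Zilber's theorem was extended to superstable groups by Berline and Lascar \cite{berline_lascar}, to groups in pseudofinite fields by Hrushovski and Pillay \cite{hrushovski_pillay}, and to supersimple groups by Wagner \cite{wagner}. Each of these uses a rank that detects infinite index, and produces a definable or type-definable subgroup. We know of no earlier version for arbitrary groups of finite dp-rank. In the o-minimal abelian setting, the existence of generic sets in definably generated groups was conjectured by Eleftheriou and Peterzil \cite{eleftheriou_peterzil}. Our concern here is with non-abelian groups, to which all of Theorem 3 is addressed.

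Parts of Theorem 3 were known in particular structures. For o-minimal groups, definability of the derived subgroup was studied by Baro, Jaligot and Otero \cite{bjo}; it can fail, by an example of Conversano (see \cite{conversano_pillay}). Peterzil, Pillay and Starchenko \cite{pps1,pps2} showed that a definably simple o-minimal group is simple unless it is definably compact. Definably simple groups in valued fields are studied in \cite{ghm}. The last two lines of work pass through linear algebraic groups, which are not available to us.

On the combinatorial side, the results of Sisask \cite{sisask} and of Conant and Pillay \cite{conant_pillay_approx} on VC-sets take small doubling or tripling as a hypothesis; for us it is the conclusion. Comparing two products factor by factor goes back to Baldwin and Saxl \cite{baldwin_saxl}, and to the proofs by Shelah \cite{shelah_g00} and Gismatullin \cite{gismatullin} that $G^{00}$ and $G^\infty$ exist. Lemma \ref{hamming} is akin to the Ramsey-theoretic lower bounds of Bourneuf, Kiladjian and Thomass\'e \cite{bkt} on the VC-dimension of completions of the gap Hamming problem. The induction in Lemma \ref{paths exist} resembles Shelah's proof of the Hales--Jewett theorem \cite{shelah_hj}. The connection between approximate subgroups and quasimorphisms is due to Hrushovski \cite{hrushovski_lascar}; see also \cite{krupinski_pillay}. The passage from Theorem 1 to Theorem 2 is an explicit instance of that connection, for which we give a direct proof in Appendix \ref{appendix}.

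\section{Preliminaries}

Sections \ref{vc section} and \ref{independence section} are needed for Section \ref{powers section}. The facts on quasimorphisms in Section \ref{qm section} are not used until Section \ref{generation section}.

\subsection{VC-theory and dp-rank}\label{vc section}

By the VC-dimension and VC-density of a set $X\subseteq\Gamma$ we mean those of its family of left translates. Thus the VC-density is the infimum of the $r$ such that the translates have $O(n^r)$ traces on any $n$ points. We use two standard facts. The first is the Sauer--Shelah lemma (see Chapter 6 of \cite{simon}) and the second is Massart's lemma \cite{massart}.

\begin{fact}\label{sauer}
A family of VC-dimension at most $D$ has at most $(n+1)^D$ traces on $n$ points.
\end{fact}

\begin{fact}\label{massart fact}
If $\mathcal V\subseteq\{0,1\}^n$ is non-empty and $\varepsilon_1,\dots,\varepsilon_n$ are independent uniform signs, then $\mathbb E\max_{v\in\mathcal V}\sum_z\varepsilon_zv_z\leqslant\sqrt{2n\ln|\mathcal V|}$.
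\end{fact}

Recall that $G$ has dp-rank at most $d$ if there is no ict-pattern of depth $d+1$ in a variable ranging over $G$; see Chapter 4 of \cite{simon}. Such a pattern consists of formulas $\phi_j(y,b_{j,c})$, for $j\in[d+1]$ and $c\in\omega$, such that for each $\eta:[d+1]\to\omega$ some $y\in G$ satisfies $\phi_j(y,b_{j,c})$ exactly when $c=\eta(j)$. We only need patterns of one shape.

\begin{definition}
Let $X\subseteq\Gamma$ be symmetric. A \emph{pattern} for $X$ of depth $n$ and width $q$ consists of elements $x_{j,c},x'_{j,c}$ (for $j\in[n]$, $c\in[q]$) and $y_\eta$ (for $\eta\in[q]^n$) such that
$$y_\eta\in x_{j,c}X\setminus x'_{j,c}X\iff c=\eta(j).$$
We write $\rk(X)\leqslant d$ if, for some $q$, there is no pattern of depth $d+1$ and width $q$.
\end{definition}

\begin{lemma}\label{rank lemma}
Let $X$ be a symmetric subset of a group.
\begin{enumerate}
\item If $X$ is definable in a group of dp-rank at most $d$, then $\rk(X)\leqslant d$.
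\item If $X$ has VC-density less than $d+1$, for instance if it has VC-dimension at most $d$, then $\rk(X)\leqslant d$.
\item If $\rk(X)\leqslant d$, then $X$ has finite VC-dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is immediate by compactness. For the rest, note that $y\in xX$ if and only if $x\in yX$. In a pattern of depth $d+1$ and width $q$, the translates $y_\eta X$ thus have $q^{d+1}$ distinct traces on at most $2(d+1)q$ points, which gives (2). Conversely, any shattered set of size $2(d+1)q$ yields such a pattern, which gives (3).
\end{proof}

\subsection{Independent tuples}\label{independence section}

Given a group $\Gamma$, regard it as a structure in which \emph{every} element, relation and function is named, and let $\Gamma^*$ be a monster model of its theory. We use the same letter for a subset of $\Gamma$ and its interpretation in $\Gamma^*$. Types, indiscernibility and the relation $\equiv$ are taken over $\varnothing$ in this full language. So a type in $m$ variables is an ultrafilter $p$ on $\Gamma^m$, and we write $\forall^px$ for `for $p$-almost all $x$'.

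We call finite tuples $c_1,\dots,c_n$ from $\Gamma^*$, of types $p_1,\dots,p_n$, \emph{independent} if for every formula $\phi$ we have
$$\models\phi(c_1,\dots,c_n)\iff\forall^{p_1}x_1\cdots\forall^{p_n}x_n\ \phi(x_1,\dots,x_n).$$
The right-hand side defines a complete type, the usual product of the ultrafilters. The following is immediate from the definition.

\begin{fact}\label{independence}
Any types $p_1,\dots,p_n$ have independent realizations. The type of an independent sequence $(c_1,\dots,c_n)$ depends only on the types of the individual $c_i$. If $c_1,\dots,c_n$ are independent and each $b_i$ is a subtuple, or more generally a $\varnothing$-definable function, of $c_i$, then $b_1,\dots,b_n$ are independent.
\end{fact}

\subsection{Word metrics and quasimorphisms}\label{qm section}

If $S\subseteq\Gamma$ is a normal set, let $|x|$ be the least $m$ with $x\in S^m$, or $\infty$ if there is none. Put $\dist(x,y)=|x^{-1}y|$. This distance is invariant under left and right translation, so
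\begin{equation}\label{product inequality}
\dist(x_1\cdots x_n,\ y_1\cdots y_n)\leqslant\sum_i\dist(x_i,y_i).
\end{equation}

A map $\psi$ from a group to a normed space is a \emph{homogeneous quasimorphism} if $\psi(x^n)=n\psi(x)$ for all $n\in\Z$ and $\|\psi(xy)-\psi(x)-\psi(y)\|$ is bounded. Such a map is constant on conjugacy classes, and hence bounded on the set of commutators. The first two facts below are in Chapter 2 of \cite{calegari}, the second being a consequence of Bavard's duality theorem \cite{bavard}. The third follows from \cite{bestvina_fujiwara} and \cite{osin}.

\begin{fact}\label{qm facts}
\begin{enumerate}
\item If $\Gamma$ is amenable, then $Q(\Gamma)=\Hom(\Gamma,\R)$.
\item If $Q(\Gamma)=\Hom(\Gamma,\R)$ and $x\in[\Gamma,\Gamma]$, then the commutator length of $x^n$ is $o(n)$.
\item If $\Gamma$ is acylindrically hyperbolic, then $Q(\Gamma)/\Hom(\Gamma,\R)$ is infinite-dimensional.
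\end{enumerate}
\end{fact}

\section{Powers of normal sets}\label{powers section}

Until Section \ref{main section}, \underline{fix a group $\Gamma$, a normal set $S\subseteq\Gamma$, and a symmetric set $X\subseteq\Gamma$} such that
$$\rk(X)\leqslant d\qquad\text{and}\qquad S^{2d}\subseteq X.$$
Let $Z$ be the union of the conjugates of $X^2$. We work in $\Gamma^*$, where these hypotheses continue to hold. Our aim is to show that any two elements of $S^k$ with the same type differ by an element of $Z$, however large $k$ is.

\subsection{Short steps}

\begin{definition}
A pair $(a,b)$ from $\Gamma^*$ is a \emph{short step} if $a^{-1}b\in S^2$ and some infinite indiscernible sequence begins with $a,b$. A \emph{path} of length $L$ is a sequence $\alpha_0,\dots,\alpha_L$ in which each $(\alpha_u,\alpha_{u+1})$ is a short step.
\end{definition}

Every pair $(a,a)$ is a short step. If $(a,b)$ is a short step then so is $(b,a)$, as one sees by reversing an indiscernible sequence indexed by $\Z$. Being a short step is a type-definable condition: it says that $a^{-1}b\in S^2$ and that, for each $\ell$ and each finite set $\Delta$ of formulas, some $\Delta$-indiscernible sequence of length $\ell$ begins with $a,b$.

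\begin{lemma}\label{insertion}
Let $c_1,\dots,c_n$ be independent. Suppose that $(a,b)$ is a short step contained in $c_j$, and that $P,Q\in\Gamma^*$ are $\varnothing$-definable functions of $(c_i)_{i\neq j}$. Then $(PaQ,PbQ)$ is a short step.
\end{lemma}
\begin{proof}
Clearly $\dist(PaQ,PbQ)\leqslant2$. Let $I$ be an initial segment, of length $\ell$, of an indiscernible sequence beginning with $a,b$. Take independent realizations of the types of $c_1,\dots,c_{j-1},I,c_{j+1},\dots,c_n$. By Fact \ref{independence}, the new copy of $I$ is indiscernible over the other tuples. Multiplying it by the new copies of $P$ and $Q$ therefore gives an indiscernible sequence of length $\ell$. By Fact \ref{independence} again, its first two terms have the same type as $(PaQ,PbQ)$.
\end{proof}

\subsection{Independent steps}

Here is the only place where the value of $d$ matters.

\begin{lemma}\label{hamming}
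For any $n$, if $(a_1,b_1),\dots,(a_n,b_n)$ are independent short steps, then
$$(a_1\cdots a_n)^{-1}(b_1\cdots b_n)\in X.$$
\end{lemma}
\begin{proof}
Suppose not, and choose a counterexample for which $J=\{i:a_i\neq b_i\}$ is as small as possible. By (\ref{product inequality}) the displayed element lies in $S^{2|J|}$, so $|J|>d$. Choose $J_0\subseteq J$ of size $d+1$. For an arbitrary $q$, we will build a pattern of width $q$ with rows indexed by $J_0$, contradicting $\rk(X)\leqslant d$.

For each $i\in[n]$ take an indiscernible sequence $I_i=(e_{i,0},\dots,e_{i,2q})$ with $(e_{i,0},e_{i,1})\equiv(a_i,b_i)$, in such a way that $I_1,\dots,I_n$ are independent. For $\eta:J_0\to[q]$ let
$$y_\eta=e_{1,m_1}\cdots e_{n,m_n},\quad\text{where } m_i=2\eta(i)\text{ for }i\in J_0\text{ and }m_i=1\text{ otherwise}.$$
For $j\in J_0$ and $m\in[2q]$, let $z_{j,m}$ be the product $e_{1,0}\cdots e_{n,0}$ with its $j$-th factor replaced by $e_{j,m}$.

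Compare $z_{j,m}$ and $y_\eta$ factor by factor. The $n$ pairs of factors are independent, and for $i\neq j$ the $i$-th pair has the type of $(a_i,b_i)$. There are three cases for the $j$-th pair.
\begin{itemize}
\item If $m<2\eta(j)$, it has the type of $(a_j,b_j)$. So $z_{j,m}^{-1}y_\eta\notin X$ by Fact \ref{independence}.
\item If $m=2\eta(j)$, its two entries are equal. So $z_{j,m}^{-1}y_\eta\in X$ by minimality of $J$.
\item If $m>2\eta(j)$, it has the type of $(b_j,a_j)$. So the truth value of $z_{j,m}^{-1}y_\eta\in X$ depends only on $j$.
\end{itemize}
It follows that $y_\eta\in z_{j,2c}X\setminus z_{j,2c-1}X$ if and only if $c=\eta(j)$, which is the desired pattern.
\end{proof}

\subsection{The ends of a path are close}

The steps along a path are far from independent, so Lemma \ref{hamming} does not apply to them directly. We apply it instead to many independent copies of the whole path, taking at most one step in each copy.

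\begin{lemma}\label{exchange}
If $\alpha_0,\dots,\alpha_L$ is a path, then $\alpha_0^{-1}\alpha_L\in Z$.
\end{lemma}
\begin{proof}
We may assume $L\geqslant1$. Suppose that $\alpha_0^{-1}\alpha_L\notin Z$. Let $n$ be large, and let $(\alpha_{z,0},\dots,\alpha_{z,L})$, for $z\in[n]$, be independent realizations of the type of the path. For $u\in\{0,\dots,L\}^n$ write
$$\alpha(u)=\alpha_{1,u_1}\cdots\alpha_{n,u_n},$$
and let $u[z\mapsto t]$ be $u$ with its $z$-th coordinate changed to $t$. By Lemma \ref{hamming},
\begin{equation}\label{adjacent}
\alpha(u)^{-1}\alpha(v)\in X\quad\text{whenever }|u_z-v_z|\leqslant1\text{ for all }z.
\end{equation}

Choose $b\in\{0,\dots,L-1\}^n$ and $\sigma\in\{0,1\}^n$ uniformly and independently at random. For $z\in[n]$, let $f_z(b,\sigma)$ be $1$ if
$$\alpha(b[z\mapsto0])^{-1}\alpha(b+\sigma)\in X,$$
and $0$ otherwise. This depends on $b_z$ and $\sigma_z$ only through $t=b_z+\sigma_z$. Let $p_z(t)$ be its average over the remaining coordinates, for a given $t\in\{0,\dots,L\}$.

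By (\ref{adjacent}) we have $p_z(0)=1$. We claim that $p_z(L)=0$. Otherwise there are $b,\sigma$ with $b_z+\sigma_z=L$ and $f_z(b,\sigma)=1$. Put $x=\alpha(b[z\mapsto0])$, $x'=\alpha(b[z\mapsto L])$ and $y=\alpha(b+\sigma)$. Then $x^{-1}y\in X$ by assumption, and $x'^{-1}y\in X$ by (\ref{adjacent}), so $x^{-1}x'\in X^2$. But $x^{-1}x'$ is a conjugate of $\alpha_{z,0}^{-1}\alpha_{z,L}$, which does not lie in $Z$. This proves the claim.

Set $\varepsilon_z=1-2\sigma_z$. Then for every $z$,
$$\mathbb E[\varepsilon_zf_z]=\frac1{2L}\sum_{t=0}^{L-1}\bigl(p_z(t)-p_z(t+1)\bigr)=\frac1{2L}.$$
So we may fix $b$ with $\mathbb E_\sigma\sum_z\varepsilon_zf_z(b,\sigma)\geqslant n/2L$. For this $b$, the vector $(f_z(b,\sigma))_{z\in[n]}$ records the trace of the translate $\alpha(b+\sigma)X$ on the points $\alpha(b[z\mapsto0])$, and these points do not depend on $\sigma$. By Lemma \ref{rank lemma}(3), $X$ has finite VC-dimension $D$. Facts \ref{sauer} and \ref{massart fact} now give
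$$\frac n{2L}\leqslant\sqrt{2nD\ln(n+1)},$$
which is false for large $n$.
\end{proof}

\subsection{Existence of paths}

To get from $s_1\cdots s_k$ to $s'_1\cdots s'_k$ one would like to change one letter at a time. But the intermediate products need not have the same type, so these changes need not be short steps. The remedy is to surround the word with many copies of itself. We can then hand the last letter over to another copy, change the remaining letters by induction, and take a letter back.

\begin{lemma}\label{paths exist}
Let $\bar s=(s_1,\dots,s_k)$ and $\bar s'=(s'_1,\dots,s'_k)$ be tuples from $S$, in $\Gamma^*$, with $\bar s\equiv\bar s'$. For each $t\in\{0,\dots,k\}$ there are $A,B\in\Gamma^*$ such that $(A,B,\bar s)\equiv(A,B,\bar s')$ and there is a path of length $2t$ from $As_1\cdots s_tB$ to $As'_1\cdots s'_tB$.
\end{lemma}
\begin{proof}
For $t=0$ take $A=B=1$. Suppose that we have $A$, $B$ and a path $\bar\alpha$ for some $t<k$. Write
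$$g=As_1\cdots s_tB,\qquad h=As_1\cdots s_{t+1}B,$$
and define $g',h'$ in the same way from $\bar s'$. Then $\dist(g,h)\leqslant1$ and $(g,h)\equiv(g',h')$, and $\bar\alpha$ leads from $g$ to $g'$.

The conclusion for $t+1$ is a type-definable condition on $\bar s$, $\bar s'$, the two new elements and the new path. By compactness and homogeneity, it therefore suffices to do the following for a given $\ell\geqslant2$ and finite set of formulas $\Delta$. We must satisfy the conclusion for \emph{some} realization of $\operatorname{tp}(\bar s,\bar s')$, except that the first step, and the reverse of the last step, need only have length at most $2$ and begin $\Delta$-indiscernible sequences of length $\ell$.

Take independent realizations $\tau_1,\dots,\tau_q$ of the type of $\tau=(A,B,\bar s,\bar s',\bar\alpha)$. Write $A_m,B_m,\bar s_m,\bar s'_m,g_m,h_m$, and so on, for the data belonging to $\tau_m$. Let
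$$W_m=g_1\cdots g_{m-1}\,h_m\,g_{m+1}\cdots g_q.$$
Each $W_m$ is within distance $1$ of $g_1\cdots g_q$, so any two of them are within distance $2$. For $q$ large enough, Ramsey's theorem gives a $\Delta$-indiscernible subsequence of $(W_m)$ of length $\ell$. Let $W_j,W_i$ be its first two terms, with $j<i$, and put
$$P=g_1\cdots g_{j-1},\qquad Q_0=g_{j+1}\cdots g_q,\qquad Q=g_{j+1}\cdots g_{i-1}\,h_i\,g_{i+1}\cdots g_q.$$
These are functions of $(\tau_m)_{m\neq j}$, and $W_j=Ph_jQ_0$ and $W_i=Pg_jQ$. Consider the sequence
$$Ph_jQ_0,\quad Pg_jQ,\quad\dots,\quad Pg'_jQ,\quad Ph'_jQ_0,$$
whose middle part is $P\bar\alpha_jQ$. The middle part is a path of length $2t$, by Lemma \ref{insertion}. The first step is $(W_j,W_i)$, which is as required. Since $(g_j,h_j)\equiv(g'_j,h'_j)$, Fact \ref{independence} gives
$$(Ph'_jQ_0,\ Pg'_jQ)\equiv(Ph_jQ_0,\ Pg_jQ),$$
so the reverse of the last step is as required too.

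Finally, put $A^+=PA_j$ and $B^+=B_jQ_0$. The two ends of our sequence are the products of the first $t+1$ letters of $\bar s_j$ and of $\bar s'_j$, multiplied by $A^+$ on the left and $B^+$ on the right. Since $(A_j,B_j,\bar s_j)\equiv(A_j,B_j,\bar s'_j)$, Fact \ref{independence} gives $(A^+,B^+,\bar s_j)\equiv(A^+,B^+,\bar s'_j)$. This completes the induction.
\end{proof}

\subsection{Main result}\label{main section}

\begin{theorem}\label{main}
Let $\Gamma$ be a group, $S\subseteq\Gamma$ a normal set, and $X\subseteq\Gamma$ a symmetric set with $\rk(X)\leqslant d$ and $S^{2d}\subseteq X$. Let $Z$ be the union of the conjugates of $X^2$. Then every $S^k$ is covered by finitely many left translates of $Z$.
\end{theorem}
\begin{proof}
Otherwise there are $a_1,a_2,\ldots\in S^k$ with $a_i^{-1}a_m\notin Z$ for all $i<m$. Let $p$ be a non-principal ultrafilter concentrated on $\{a_1,a_2,\dots\}$, and let $a,a'\in\Gamma^*$ be independent realizations of $p$. Then $a\equiv a'$ and $a^{-1}a'\notin Z$.

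Write $a=s_1\cdots s_k$ with $s_i\in S$, and choose $\bar s'$ with $(a,\bar s)\equiv(a',\bar s')$. By Lemma \ref{paths exist} there is a path from $AaB$ to $Aa'B$, for some $A,B$. By Lemma \ref{exchange} we get $B^{-1}a^{-1}a'B\in Z$. As $Z$ is closed under conjugation, this is a contradiction.
\end{proof}

\begin{theorem}\label{dp main}
Let $G$ have dp-rank at most $d$ and let $S\subseteq G$ be a definable normal set. Then $S^{4d}$ is an approximate subgroup. The same holds for the points of $G$ in any model over which $G$ and $S$ are defined.
\end{theorem}
\begin{proof}
Apply Theorem \ref{main} with $X=S^{2d}$, using Lemma \ref{rank lemma}(1). Here $Z=S^{4d}$.
\end{proof}

\begin{corollary}\label{finitary}
For each $d$ there is $K$ with the following property. If $S$ is a normal set in any group and $S^{2d}$ has VC-dimension at most $d$, then $S^{8d}$ is covered by $K$ left translates of $S^{4d}$.
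\end{corollary}
\begin{proof}
An ultraproduct of counterexamples with $K\to\infty$ would contradict Theorem \ref{main} and Lemma \ref{rank lemma}(2).
\end{proof}

\begin{question}
Is some bounded power of a definable normal set an approximate subgroup in every group of finite burden?
\end{question}

Both Lemma \ref{hamming} and Lemma \ref{exchange} use NIP essentially, so this would need a different argument.

\section{The group generated by a normal set}\label{generation section}

Throughout this section, \underline{assume that $G$ has finite dp-rank}.

\subsection{Indecomposability}

\begin{theorem}\label{generation}
Let $S$ be a definable normal set in $G$, or in the group $G(M)$ of points in a model $M$. Let $\Gamma=\langle S\rangle$, with the word norm $|\cdot|$ of $S$. There are a finite-dimensional normed space $V$, a map $\psi:\Gamma\to V$ and constants $C,D$ such that:
\begin{enumerate}
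\item $\psi(x^n)=n\psi(x)$ and $\|\psi(xy)-\psi(x)-\psi(y)\|\leqslant D$ for all $x,y\in\Gamma$ and $n\in\Z$;
\item $\frac12|x|-C\leqslant\|\psi(x)\|\leqslant|x|$ for all $x\in\Gamma$, and every point of $V$ is within a fixed distance of $\psi(\Gamma)$;
\item every homogeneous quasimorphism $\Gamma\to\R$ that is bounded on $S$ is the composite of $\psi$ with a linear form;
\item every automorphism $\theta$ of $\Gamma$ preserving $S$ induces a linear isometry of $V$ taking each $\psi(x)$ to $\psi(\theta x)$.
\end{enumerate}
In particular, $\Gamma=S^n$ for some $n$ if and only if $V=0$.
\end{theorem}
\begin{proof}
By Theorem \ref{dp main}, $\Gamma$ and $S$ satisfy the hypothesis of Proposition \ref{euclidean}, which gives exactly (1)--(4). The last sentence follows from (1) and (2).
\end{proof}

In the monster model, $\Gamma$ is definable if and only if $\Gamma=S^n$ for some $n$, by compactness. So Theorem 2 follows. Here are two situations in which the obstruction $V$ disappears for simple reasons.

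\begin{corollary}
Let $M$ be a model.
\begin{enumerate}
\item If $G(M)$ is a torsion group, then every definable normal set in $G(M)$ generates a definable subgroup.
\item If $G(M)$ is amenable, for instance solvable, then the normal closure of any definable subgroup of $G(M)$ is definable.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), $\psi$ vanishes by homogeneity. In (2), let $S$ be the union of the conjugates of the subgroup. Then $\psi$ is bounded on $S$, and $S$ is closed under taking powers, so $\psi$ vanishes on $S$. By Fact \ref{qm facts}(1) $\psi$ is a homomorphism, so it vanishes on $\Gamma$.
\end{proof}

\subsection{Commutators}

In this subsection $S$ is the set of commutators, which is a definable normal set. For $a,b$ in the group put
$$z_n(a,b)=(ab)^nb^{-n}a^{-n}.$$
Since $(ab)^n$ is $a^n$ times a product of $n$ conjugates of $b$, inequality (\ref{product inequality}) shows that $z_n(a,b)\in S^n$. If $\varphi$ is a real homogeneous quasimorphism and $c(a,b)=\varphi(ab)-\varphi(a)-\varphi(b)$, then
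\begin{equation}\label{cocycle approximation}
\bigl|\,n\,c(a,b)-\varphi(z_n(a,b))\,\bigr|\leqslant2\sup|c|.
\end{equation}

\begin{theorem}\label{commutator}
For any model $M$, the space $Q(G(M))/\Hom(G(M),\R)$ is finite-dimensional. It is zero if and only if $G(M)$ has finite commutator width. In particular, $G(M)$ has no acylindrically hyperbolic quotient.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the derived subgroup of $G(M)$, and let $\psi:\Gamma\to V$ be as in Theorem \ref{generation}. Each $\varphi\in Q(G(M))$ is bounded on $S$, so its restriction to $\Gamma$ is given by a linear form on $V$. By (\ref{cocycle approximation}), this restriction vanishes if and only if $\varphi$ is a homomorphism. Thus the quotient space embeds in the dual of $V$. So it is finite-dimensional, and it is zero if $V=0$.

Conversely, if $V\neq0$, pick $x\in\Gamma$ with $\psi(x)\neq0$. Then $|x^n|\geqslant n\|\psi(x)\|$, so the quotient space is non-zero by Fact \ref{qm facts}(2).

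The last sentence follows from Fact \ref{qm facts}(3), since pulling back along a surjection is injective on quasimorphisms modulo homomorphisms.
\end{proof}

The quasimorphisms in this theorem need not be definable in any sense. However, Theorem \ref{dp main} forces their coboundaries to be uniform limits of definable functions, and this lets us average against a Keisler measure.

\begin{theorem}\label{amenable}
If $G$ is definably amenable, then $G$ has finite commutator width, so $[G,G]$ is definable.
\end{theorem}
\begin{proof}
Let $\mu$ be a left-invariant finitely additive probability measure on the definable subsets of $G$. By Theorem \ref{commutator}, it suffices to show that each $\varphi\in Q(G)$ is a homomorphism. Define $c$ from $\varphi$ as above.

By Theorem \ref{dp main} there is $N$ such that each $S^n$ splits into finitely many definable pieces, each contained in a left translate of $S^N$. As $\varphi$ is bounded on $S^N$, its oscillation on each piece is bounded by a constant independent of $n$. So by (\ref{cocycle approximation}), $c$ is uniformly within $O(1/n)$ of a function with finitely many values and definable fibres. We may therefore define the bounded function
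$$u(a)=\int c(a,x)\,d\mu(x).$$
Integrating the identity $c(a,b)+c(ab,x)=c(b,x)+c(a,bx)$ in $x$ gives $c(a,b)=u(a)+u(b)-u(ab)$. Hence $\varphi+u$ is a homomorphism. Then $u$ is homogeneous as well as bounded, so $u=0$.
\end{proof}

This applies in particular to stable groups, to fsg groups and to groups definable in pseudofinite structures, provided that they have finite dp-rank.

\subsection{Definably simple groups}

We call $G$ \emph{definably simple} if it is non-abelian and has no proper non-trivial definable normal subgroup. We first show that $G^{00}$ acts trivially on the spaces $V$.

\begin{lemma}\label{trivial action}
In the setting of Theorem \ref{generation}, in the monster model, we have $\psi(x^h)=\psi(x)$ for all $x\in\Gamma$ and $h\in G^{00}$.
\end{lemma}
\begin{proof}
By Theorem \ref{generation}(4), conjugation gives a homomorphism from $G$ to the isometry group of $V$. Its kernel $K$ has index at most $2^{\aleph_0}$, so it suffices to show that $K$ is type-definable. Fix an integer $m\geqslant2(C+D)$. If $h\in K$ and $x\in\Gamma$, then $\|\psi([x,h])\|\leqslant D$, so $[x,h]\in S^m$. Conversely, suppose that $[x,h]\in S^m$ for all $x\in\Gamma$. Then $\|\psi(x^h)-\psi(x)\|\leqslant m+D$ for all $x\in\Gamma$, and replacing $x$ by its powers shows that $h\in K$. Thus
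$$K=\bigcap_k\{h\in G:[x,h]\in S^m\text{ for all }x\in S^k\}.\qedhere$$
\end{proof}

\begin{theorem}\label{simple}
Suppose that $G$ is definably simple and $G=G^{00}$. Then every non-trivial normal subgroup of $G$ contains $[G,G]$. Consequently, an infinite perfect definably simple group of finite dp-rank is simple if and only if $G=G^{00}$.
\end{theorem}
\begin{proof}
Let $g\neq1$, and let $S$ consist of $1$ and the conjugates of $g^{\pm1}$. Take $\Gamma,\psi,C,D$ from Theorem \ref{generation}. We must show that $[G,G]\subseteq\Gamma$. Consider
$$E=\{x\in G:\text{there is $n$ such that }[x,h]\in S^n\text{ for all }h\in G\}.$$
The identities $[xy,h]=[x,h]^y[y,h]$ and $[x^{-1},h]=([x,h]^{-1})^{x^{-1}}$ show that $E$ is a subgroup. It is clearly normal, and it contains $g$.

We claim that $E$ is definable. Let $x\in E$, and put $\theta(h)=\psi([x,h])$, a bounded function of $h\in G$. We have $[x,hh']=[x,h'][x,h]^{h'}$, so Lemma \ref{trivial action} gives
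$$\|\theta(hh')-\theta(h)-\theta(h')\|\leqslant D.$$
Hence $n\|\theta(h)\|\leqslant\|\theta(h^n)\|+nD$ for all $n\geqslant1$, and so $\|\theta(h)\|\leqslant D$. Therefore $|[x,h]|\leqslant2(C+D)$. This bound does not depend on $x$, which proves the claim.

By definable simplicity $E=G$, so every commutator lies in $\Gamma$. For the last sentence of the theorem, note that in an infinite group $G^{00}$ is a non-trivial normal subgroup.
\end{proof}

By Theorem \ref{amenable}, perfectness is automatic when $G$ is definably amenable. We do not know whether it is automatic in general.

\section{Quotients of arbitrary NIP groups}

\subsection{Connected quotients}

Let $H$ be a type-definable normal subgroup of $G$. If $U\supseteq H$ is definable, then the intersection of all conjugates of $U\cap U^{-1}$ is a definable normal set containing $H$. So by compactness:
\begin{quote}
($\ast$) for every definable $U\supseteq H$ and every $n$, there is a definable normal set $S\supseteq H$ with $S^n\subseteq U$.
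\end{quote}
The images of the definable supersets of $H$ therefore form a neighbourhood basis at the identity for a Hausdorff group topology on $G/H$. If $H$ has bounded index, this is the logic topology.

Combining ($\ast$) with Theorem \ref{dp main} gives an analogue of the fact that type-definable subgroups of stable groups are intersections of definable subgroups.

\begin{corollary}\label{intersection}
If $G$ has finite dp-rank, then every type-definable normal subgroup of $G$ is an intersection of definable normal approximate subgroups.
\end{corollary}

For general NIP groups we obtain the following.

\begin{theorem}\label{connected}
Suppose that $T$ is NIP and that $H$ is a normal subgroup of $G$ defined by $\kappa\geqslant\aleph_0$ formulas. Then the intersection of the open subgroups of $G/H$ has size at most $2^\kappa$. In particular, if $G/H$ is connected, then $H\supseteq G^{00}$ and $G/H$ is compact.
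\end{theorem}
\begin{proof}
By ($\ast$) there is a family $(X_i:i<\kappa)$ of definable normal sets containing $H$ with $\bigcap_iX_i^4=H$. By NIP and Lemma \ref{rank lemma}(2), we have $\rk(X_i)\leqslant d_i$ for some $d_i\geqslant1$. By ($\ast$) again, choose a definable normal set $S_i\supseteq H$ with $S_i^{2d_i}\subseteq X_i$. Then $\langle S_i\rangle/H$ is an open subgroup of $G/H$. By Theorem \ref{main}, $\langle S_i\rangle$ is covered by countably many left translates of $X_i^2$.

To each $a\in\bigcap_i\langle S_i\rangle$ assign, for every $i$, one of these translates containing $a$. If $a$ and $a'$ receive the same assignment, then $a^{-1}a'\in\bigcap_iX_i^4=H$. There are at most $\aleph_0^\kappa=2^\kappa$ assignments, which gives the bound. A connected group has no proper open subgroup, so the last sentence follows.
\end{proof}

This fails without NIP. For example, one can take a saturated model of the theory of an ultraproduct of symmetric groups, with predicates for the balls of the normalized Hamming metric, and let $H$ be the subgroup of infinitesimal elements.

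\begin{question}
Does Corollary \ref{intersection} hold in every NIP group?
\end{question}

\subsection{Local $G/G^{00}$}

In this subsection $T$ is arbitrary. A formula $\phi(x,y)$ implying $x\in G$ is \emph{bi-invariant} if left and right translates of its instances are again instances. A \emph{$\phi$-formula} is a Boolean combination of instances. The \emph{VC-codensity} of $\phi$ is the infimum of the $r$ such that there are $O(n^r)$ $\phi$-types over any $n$ parameters. We need the following, for which see Section 7 of \cite{stonestrom} and Section 4 of \cite{conant_pillay}.

\begin{fact}\label{local fact}
If $\phi$ is bi-invariant and NIP, then there is a smallest subgroup $G^{00}_\phi$ of bounded index that is type-definable by $\phi$-formulas. It is normal, $G/G^{00}_\phi$ is a compact Hausdorff group, and the preimage in $G$ of any closed subset of $G/G^{00}_\phi$ is type-definable by $\phi$-formulas.
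\end{fact}

As in \cite{hrushovski} and \cite{stonestrom}, we bound dimension by a packing argument. The invariant measure that this requires is obtained in \cite{stonestrom} from the Ellis group, which is why a global NIP assumption appears there. We observe that a single cyclic subgroup already provides it.

\begin{proposition}\label{local}
Let $\phi$ be a bi-invariant NIP formula of VC-codensity $\delta$. Then every Lie quotient of $G/G^{00}_\phi$ has rank at most $\delta$. Hence $G/G^{00}_\phi$ is an inverse limit of compact Lie groups of dimension at most $4\delta^2$.
\end{proposition}
\begin{proof}
Let $\pi:G\to\Lambda$ be the map onto a Lie quotient. Identify a maximal torus of $\Lambda$ with $\R^r/\Z^r$, and write $\|\cdot\|$ for the sup-distance to $0$ in it. We may assume $r\geqslant1$. By Fact \ref{local fact} and compactness, some $\phi$-formula $X$ contains the preimage of a neighbourhood of the identity, while $\pi(X)$ meets the torus only in points with $\|t\|<1/8$. Choose $g\in G$ such that $\theta=\pi(g)$ generates a dense subgroup of the torus, and let $A=\{n\in\Z:g^n\in X\}$. Let $m$ be an invariant mean on $\Z$. The set $A$ is syndetic, so $\beta:=m(A)>0$.

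The function $\rho(n)=m(A\triangle(A+n))$ is subadditive, and it equals $2\beta$ when $\|n\theta\|\geqslant1/4$. Let $\ell\geqslant4$ be even. If $\|n\theta\|\geqslant1/\ell$, then $\|jn\theta\|\geqslant1/4$ for some $j\in[\ell]$, so $\rho(n)\geqslant2\beta/\ell$. By density of $\Z\theta$, there are thus $K=(\ell/2)^r$ translates of $A$ whose pairwise symmetric differences have mean at least $2\beta/\ell$.

Pick one integer in each atom of the Boolean algebra generated by these translates, and weight it by the mean of its atom. A random sample of $N=\lceil\ell\beta^{-1}\ln K\rceil$ such integers fails to distinguish a given pair of translates with probability at most $K^{-2}$. So there is a set $P$ of at most $N$ integers on which all $K$ translates have distinct traces.

On the other hand, $x\in A+n$ if and only if $g^{-n}\in Xg^{-x}$. If $X$ is built from $s$ instances of $\phi$, then so is each $Xg^{-x}$. So the trace of $A+n$ on $P$ is determined by the $\phi$-type of $g^{-n}$ over a fixed set of at most $sN$ parameters. Hence $(\ell/2)^r=O((\ell\ln\ell)^{\delta'})$ for every $\delta'>\delta$, and letting $\ell\to\infty$ gives $r\leqslant\delta$.

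By the classification of compact Lie algebras, a compact Lie group of rank $r$ has dimension at most $4r^2$. The Peter--Weyl theorem gives the last sentence.
\end{proof}

\section{Examples, and naming $G^{00}$}\label{examples}

We finish by showing that the hypotheses of Theorem 1 are needed.

\begin{example}
The exponent $4d$ cannot be replaced by anything smaller than $d$. Let $K$ be an algebraically closed field, let $G=(K^d,+)$, which has dp-rank $d$, and let $S$ be the union of the coordinate axes. For $1\leqslant n<d$, the set $S^n$ is a finite union of $n$-dimensional subspaces, while $S^{2n}$ contains a subspace of dimension $n+1$.
\end{example}

\begin{example}
Normality cannot be dropped. Let $R$ be a real closed field with an infinite element $c>0$, and let $G$ be the group of maps $x\mapsto ax+b$ with $a>0$. Let $S$ consist of the maps $x\mapsto c^{\pm1}x$ and the translations by $b$ with $|b|\leqslant1$. An element of $S^{2n}$ moves $0$ by at most $2nc^{2n}$. But $S^{4n+3}$ contains the translations by all $b$ with $|b|\leqslant c^{2n+1}$, and in particular by $3inc^{2n}$ for every $i\in\omega$. No left translate of $S^n$ contains two of these. So for $n\geqslant1$ the set $S^n$ is not an approximate subgroup.
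\end{example}

For the remaining example we use Theorem A of \cite{conant}, in the following special case.

\begin{fact}\label{conant fact}
If $A=\{a_0<a_1<\cdots\}$ is a set of positive integers with $a_{i+1}/a_i\to\infty$, then $(\Z,+,A)$ is superstable.
\end{fact}

\begin{example}
Theorem 1 fails for superstable groups, and hence for strongly dependent ones, even if the exponent is allowed to depend on $S$. Take $A$ as in Fact \ref{conant fact}, let $S=A\cup(-A)\cup\{0\}$, and fix $n$. If a signed sum of at most $6n+2$ elements of $A$ vanishes, then every sufficiently large element of $A$ has total coefficient $0$ in it. So if we take infinitely many sums of $2n+1$ distinct large elements, with pairwise disjoint sets of summands, then no two of them differ by an element of $S^{2n}$. Hence $S^n$ is not an approximate subgroup.
\end{example}

Fact \ref{conant fact} puts no restriction on the residues of the $a_i$. Naming $G^{00}$ makes all of these residues visible at once.

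\begin{theorem}\label{naming}
There is $A\subseteq\Z$ such that $T=\mathrm{Th}(\Z,+,A)$ is superstable and, for $G=(\C,+)$, the expansion of $\C$ by a predicate for $G^{00}$ has the independence property.
\end{theorem}
\begin{proof}
Let $\widehat\Z=\prod_p\Z_p$, and let $E=\prod_p\{0,1\}$, a closed subset. Choose a sequence $(e_i)$ in $E$ that has every point of $E$ as a cluster point. Choose positive integers $a_i\equiv e_i\pmod{i!}$ with $a_{i+1}>(i+1)a_i$, and let $A$ be the set of the $a_i$. Then $T$ is superstable by Fact \ref{conant fact}, and the closure of $A$ in $\widehat\Z$ is $A\cup E$.

By stability, $G^{00}$ is the intersection of the definable subgroups of finite index, so $G^{00}=\bigcap_{n\geqslant1}nG$. This is the kernel of the natural surjection $\pi:G\to\widehat\Z$. By saturation, $\pi(A(\C))$ is the closure of $A$. So in the expansion, the formula $x+y\in A+G^{00}$ says that $\pi(x)+\pi(y)\in A\cup E$.

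Let $p_1,p_2,\dots$ be the primes greater than $3$. Let $y_j\in\widehat\Z$ have coordinate $1$ at $p_j$ and $0$ elsewhere. For a set $W$ of indices, let $x_W$ have coordinate $1$ at the prime $2$ and at each $p_j$ with $j\in W$, and $0$ elsewhere. The element $x_W+y_j$ has coordinate $1$ at $2$ and coordinate $0$ at $3$, so it is not an integer. It lies in $E$ if and only if $j\notin W$. Lifting these elements to $G$ shows that the formula has the independence property.
\end{proof}

\appendix
\section{Bi-invariant word metrics}\label{appendix}

Here we prove the geometric statement used in Theorem \ref{generation}. It involves no model theory, and should be compared with the general results of \cite{hrushovski_lascar} on approximate subgroups.

\begin{proposition}\label{euclidean}
Let $\Gamma$ be generated by a normal set $S$. Suppose that, for some $N$, every $S^k$ is covered by finitely many left translates of $S^N$. Then there are $V,\psi,C,D$ satisfying (1)--(4) of Theorem \ref{generation}.
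\end{proposition}

Keep these hypotheses, and let $R=2N$. For each $k$, fix a finite set $F_k\subseteq S^k$ and a map $t\mapsto\bar t$ from $S^k$ to $F_k$ with $\dist(t,\bar t)\leqslant R$. Define
$$\kappa(g)=\sup_{h\in\Gamma}\dist(g,g^h),\qquad\tau(g)=\lim_n|g^n|/n.$$
By (\ref{product inequality}), $\tau$ is $1$-Lipschitz. Moving one factor of a product past several others replaces it by a conjugate. So
\begin{equation}\label{rearrangement}
\text{any rearrangement of }x_1\cdots x_m\text{ is within }\textstyle\sum_i\kappa(x_i)\text{ of }x_1\cdots x_m.
\end{equation}

\begin{lemma}\label{sublinear}
For each $\varepsilon>0$ there is $C_\varepsilon$ with $\kappa(g)\leqslant\varepsilon|g|+C_\varepsilon$ for all $g$.
\end{lemma}
\begin{proof}
Choose $k\geqslant1$ with $4R\leqslant\varepsilon k$. Each $h\in\Gamma$ determines a map $f\mapsto\overline{f^h}$ from $F_k$ to itself. Choose a finite set $E\subseteq\Gamma$ realizing all the maps that occur. If $h$ and $e\in E$ determine the same map, then $\dist(t^h,t^e)\leqslant4R$ for all $t\in S^k$. Any $g$ is a product of at most $|g|/k+1$ elements of $S^k$, so $\dist(g^h,g^e)\leqslant\varepsilon|g|+4R$. Finally, $\dist(g^e,g)\leqslant2|e|$.
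\end{proof}

\begin{lemma}\label{undistorted}
There is $C$ with $\tau(g)\geqslant\frac12|g|-C$ for all $g$.
\end{lemma}
\begin{proof}
By Lemma \ref{sublinear}, choose $k\geqslant1$ with $R+\kappa(t)\leqslant k/4$ for all $t\in S^k$, and write $F=F_k$. The \emph{content} of a sequence $(t_1,\dots,t_m)$ from $S^k$ is the vector in $\mathbb N^F$ that counts how often each element of $F$ occurs among the $\bar t_i$. By (\ref{product inequality}) and (\ref{rearrangement}), two sequences of length $m$ with the same content have products within distance $mk/2$.

Call such a sequence \emph{geodesic} if $|t_1\cdots t_m|=mk$. Deleting a factor changes the norm by at most $k$, so every subsequence of a geodesic sequence is geodesic. Thus the set $\mathcal D$ of contents of geodesic sequences is downwards closed. For each $A\subseteq F$ that supports a vector outside $\mathcal D$, choose $M_A$ with $M_A\mathbf 1_A\notin\mathcal D$. Let $M$ bound all the $M_A$. Then for any $a\in\mathcal D$, every vector supported on $\{f:a_f\geqslant M\}$ lies in $\mathcal D$.

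Given $g$, cut a shortest word for it into blocks, writing $g=t_1\cdots t_mr$ with $(t_1,\dots,t_m)$ geodesic and $|r|<k$. Delete $r$, and delete every $t_i$ for which $\bar t_i$ occurs fewer than $M$ times. What remains is a geodesic sequence, of length $m'$ say, whose product $g'$ is within $C'=k(1+M|F|)$ of $g$. The $n$-fold repetition of this sequence has the content of a geodesic sequence, so $|g'^n|\geqslant nm'k/2=n|g'|/2$. Hence $\tau(g)\geqslant\tau(g')-C'\geqslant\frac12|g|-\frac32C'$.
\end{proof}

\begin{lemma}\label{bounded commutators}
There is $D$ with $\kappa(g)\leqslant D$ for all $g$.
\end{lemma}
\begin{proof}
Let $c=[g,h]$. Then $(g^n)^h=(gc)^n$ is $g^n$ times a product of $n$ conjugates of $c$, so it is within $n\kappa(c)$ of $g^nc^n$. It is also within $2|h|$ of $g^n$. Hence $|c^n|\leqslant n\kappa(c)+2|h|$, and so $\tau(c)\leqslant\kappa(c)$. The previous two lemmas now give $\frac12|c|-C\leqslant\frac14|c|+C_{1/4}$, which bounds $|c|$.
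\end{proof}

\begin{proof}[Proof of Proposition \ref{euclidean}]
For a formal sum $a=\sum_{i=1}^ma_i\langle x_i\rangle$, with $a_i\in\Z$ and $x_i\in\Gamma$, put
$$w_n(a)=x_1^{na_1}\cdots x_m^{na_m}.$$
By (\ref{rearrangement}) and Lemma \ref{bounded commutators}, writing the formal sum in a different way moves $w_n(a)$ by a distance bounded independently of $n$. For the same reason, $w_{n+n'}(a)$ is within a bounded distance of $w_n(a)w_{n'}(a)$, and $w_n(a+b)$ is within a bounded distance of $w_n(a)w_n(b)$. So
$$\nu(a)=\lim_n|w_n(a)|/n$$
exists, is subadditive, and satisfies $\nu(ja)=|j|\nu(a)$ for $j\in\Z$. It therefore extends uniquely to a seminorm on the real vector space with basis $(\langle x\rangle:x\in\Gamma)$. Let $V$ be the quotient of this space by the null vectors, and let $\psi(x)$ be the image of $\langle x\rangle$.

We have $\|\psi(x)\|=\tau(x)$, so Lemma \ref{undistorted} gives the inequalities in (2). Homogeneity of $\psi$ is clear. Since $(xy)^n$ is within $nD$ of $x^ny^n$, we get (1). Part (4) holds because the construction is canonical.

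For (3), let $\varphi$ be a real homogeneous quasimorphism that is bounded on $S$. Then $|\varphi(x)|\leqslant c|x|$ for some constant $c$, and $\varphi(w_n(a))=n\sum_ia_i\varphi(x_i)+O(1)$. Thus $|\sum_ia_i\varphi(x_i)|\leqslant c\,\nu(a)$, so the linear extension of $\varphi$ descends to $V$.

To see that $V$ is finite-dimensional, choose $k\geqslant1$ with $k\geqslant2(R+2D)$, and let $W$ be the span of $\psi(F_k)$. If $g=t_1\cdots t_m$ with $t_i\in S^k$, then $\psi(g)$ is within $m(R+2D)$ of $\sum_i\psi(\bar t_i)$. So $\psi(g)$ is within $\frac12|g|+R+2D$ of $W$. Let $v\in V$ be the image of an integral formal sum $a$. Then $\psi(w_n(a))=nv+O(1)$, so taking $g=w_n(a)$ and letting $n\to\infty$ shows that $v$ is within $\frac12\|v\|$ of $W$. By scaling and continuity the same holds for every $v\in V$. As $W$ is closed, Riesz's lemma gives $V=W$.

Finally, if $F_k=\{f_1,\dots,f_m\}$, then $\psi(f_1^{n_1}\cdots f_m^{n_m})$ is within $mD$ of $\sum_in_i\psi(f_i)$. So every point of $V$ is within a fixed distance of $\psi(\Gamma)$, which completes the proof of (2).
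\end{proof}

\end{document}
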